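\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\N{\mathbb{N}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\K{\mathcal{K}}
\def\HS{\mathrm{HS}}
\def\eps{\epsilon}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}

\begin{document}
\title[Spectral type on hyperbolic groups]{Absence of singular continuous spectrum on hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that self-adjoint convolution operators with exponentially decaying kernel on a Gromov hyperbolic group have no singular continuous spectrum. As a consequence, every Cayley graph of a nontrivial torsion-free hyperbolic group has purely absolutely continuous spectrum. We also deduce that operators of Laplace type on the universal cover of a closed negatively curved manifold of any dimension have no singular continuous spectrum.
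\end{abstract}

\maketitle

\section{Introduction}
Elliptic operators and finite range difference operators that are periodic under $\Z^d$ have no singular continuous spectrum, because their Floquet eigenvalues solve analytic equations (\cite{Tho73,GN98,Kuc16}). For finite range operators periodic under a free group the conclusion is the same, because the Green function is algebraic (\cite{Aom88,SS15,ABS20}). Periodicity alone is not enough: there are random walks with singular continuous spectrum on lamplighter groups (\cite{GV15}).

We settle here the question of the singular continuous spectrum for all hyperbolic groups. To our knowledge it was open both for their Cayley graphs and for the Laplacian on the universal cover of a closed manifold of variable negative curvature. On the geometric side, periodic operators on coverings are studied in \cite{KOS89}, and absolute continuity is known for homogeneous and for asymptotically harmonic Hadamard manifolds (\cite{BMP23}). On the discrete side, recent results give logarithmic moduli of continuity of spectral measures (\cite{Bor26}), the absence of eigenvalues on regular hyperbolic tilings (\cite{Nac26}), and the strong Atiyah conjecture for torsion-free subgroups of hyperbolic groups (\cite{SAC26}). These statements control the atoms and leave room for a singular continuous part. The distinction matters in quantum chaos, where absolute continuity of the limiting spectrum is a hypothesis of the delocalization theorems for large graphs (\cite{AS19,BLS26}).

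Neither a Floquet decomposition nor a finite system of equations for the Green function is available for a general hyperbolic group. We show instead that the operator factorizes at each energy, other than an eigenvalue, where the density of states is infinite. Such energies are then critical values of analytic functions on finite dimensional spaces of factorizations, and so they form a countable set.

Section \ref{s:harmonic} introduces the algebra $\A$ of functions $x$ on the group $\Gamma$ such that $\sum_g e^{2t|g|}|x(g)|^2<\infty$ for some $t>0$, and gives estimates for their commutators with cut-off functions. In section \ref{s:stable} we show that certain spaces of such functions, in particular annihilators of states, have finitely many generators in a strong sense. This leads in section \ref{s:division} to a division theorem and to a weighted lower bound for every injective matrix over $\A$.

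The factorization is obtained in section \ref{s:factorization}, and the countability in section \ref{s:critical}. In section \ref{s:spectrum} we deduce the main result.

\begin{thm}\label{t:main}
Let $\Gamma$ be a hyperbolic group with a word length $|\cdot|$, and let $\K$ be a separable Hilbert space. Let $H(g)$, $g\in\Gamma$, be compact operators on $\K$ such that $H(g^{-1})=H(g)^*$ and $\sum_g e^{2t|g|}\|H(g)\|^2<\infty$ for some $t>0$. Then the operator
\[ (Hu)(p)=\sum_{q\in\Gamma}H(pq^{-1})u(q) \]
on $\ell^2(\Gamma;\K)$ has no singular continuous spectrum. If $\K$ is finite dimensional, the density of states $\mu$ satisfies $\mu([E-\eta,E+\eta])=O(\eta)$ as $\eta\to0$, for every $E$ outside a countable set.
\end{thm}

The same section contains two applications.

\begin{thm}\label{t:cayley}
If $\Gamma$ is hyperbolic and torsion-free, every self-adjoint element of $\C[\Gamma]$ that is not a scalar has purely absolutely continuous spectrum on $\ell^2(\Gamma)$.
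\end{thm}

\begin{thm}\label{t:manifold}
Let $M$ be a closed Riemannian manifold and $\widetilde M\to M$ a connected normal covering with hyperbolic deck group. Let $\nabla$ be a unitary connection on a Hermitian vector bundle over $M$, and $V$ a smooth self-adjoint endomorphism of this bundle. Then the lift of $\nabla^*\nabla+V$ to $\widetilde M$ has no singular continuous spectrum.
\end{thm}

The last theorem covers Schr\"odinger operators and Hodge Laplacians on the universal cover of any closed negatively curved manifold. It does not exclude eigenvalues, which occur for instance on $1$-forms on the hyperbolic plane, and we do not address their existence for the scalar Laplacian.

In theorem \ref{t:main}, exponential decay cannot be weakened to decay faster than every power, even for $\Gamma=\Z$. A counterexample is multiplication by a smooth function on the circle that is strictly increasing on an arc and has there a critical set of positive measure.

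\section{Harmonic analysis on hyperbolic groups}\label{s:harmonic}
Passing from $\Gamma$ to $\Gamma*F_2$ replaces a convolution operator by a direct sum of copies of itself, and preserves our hypotheses. We may thus assume that $\Gamma$ is non-elementary.

\subsection{The metric}
From now on $|g|=|g^{-1}|$ is a multiple of the Green length of a simple random walk on $\Gamma$. We use the right-invariant distance $|pq^{-1}|$ and the Gromov product $(p|q)=\frac12(|p|+|q|-|pq^{-1}|)$. This distance is quasi-isometric to the word metric, roughly geodesic and strongly hyperbolic (\cite{BHM11,NS16}). The last property means that, for some $a>0$, the function $\varrho(p,q)=e^{-a(p|q)}$ satisfies
\begin{equation}\label{e:triangle}
\varrho(p,q)\le\varrho(p,y)+\varrho(y,q)\qquad(p,q,y\in\Gamma).
\end{equation}
We choose the multiple so small that any two points are joined by a path which is isometric up to an additive error $1/4$.

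Let $\Sigma_n=\{g:n\le|g|<n+1\}$. For all $g\in\Gamma$, $n\in\N$ and $r>0$,
\begin{gather}
\#\{y\in\Sigma_n:(gy|y)\le r\}\le C_r,\label{e:count}\\
\{y\in\Sigma_n:(gy|y)\le1\}\ne\emptyset\quad\text{if }|g|\ge n+1.\label{e:exist}
\end{gather}
Indeed $(y^{-1}|g)=|y|-(gy|y)$, so by hyperbolicity two elements $y,y'$ of the first set satisfy $|y^{-1}y'|\le C'_r$. For \eqref{e:exist}, take $y^{-1}$ on a rough geodesic from $e$ to $g$.

Two sets $F,F'$ are \emph{separated} if $(p|q)$ is bounded on $F\times F'$. A \emph{$\delta$-cone} is a nonempty set $B$ with $\varrho\le\delta$ on $B\times B$. By \eqref{e:triangle} and \eqref{e:exist} with $n$ large, the complement of a finite subset of $\Gamma$ is a finite disjoint union of $\delta$-cones. Given a $\delta$-cone $B$, we fix $y_0\in B$ and put
\begin{equation}\label{e:cones}
B'=\{p:\varrho(p,y_0)\le2\delta\},\qquad B''=\{p:\varrho(p,y_0)\ge3\delta\}.
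\end{equation}
Then $B$ and $\Gamma\setminus B'$ are separated, and so are the disjoint sets $B'$ and $B''$.

\subsection{Convolution}
Our functions on $\Gamma$ take values in Hilbert spaces, usually of matrices or of Hilbert-Schmidt operators, and $|x(g)|$ is the Hilbert norm of the value. Juxtaposition denotes convolution, and $f\cdot x$ is the pointwise product with a scalar function $f$. We identify $x$ with the operator of kernel $x(pq^{-1})$, whose norm on $\ell^2$ is written $\|x\|$. Its adjoint is $x^*(g)=x(g^{-1})^*$. A bounded operator is a convolution if and only if it commutes with the right translations $b\mapsto b\delta_y$.

We set $\tau(x)=\operatorname{tr}x(e)$. This is a faithful trace. By polar decomposition, the projections onto the closure of the range of $x$ and onto $(\ker x)^\perp$ have the same trace.

For $t\in\R$, let $\Lambda^t$ be the multiplication by $e^{t|g|}$, and let $\ell^2_t$ be the space with norm $\|x\|_t=\|\Lambda^tx\|_{\ell^2}$. In particular $\|x\|_0$ is the $\ell^2$ norm. For functions with values in a finite dimensional space, the inclusion $\ell^2_t\subset\ell^2_s$ is compact when $s<t$.

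Hyperbolic groups have the rapid decay property (\cite{Haa79,Jol90,dlH88}): there are $\kappa,C>0$ such that $\|x\|\le C\|(1+|\cdot|)^\kappa\cdot x\|_0$. Applied to absolute values, it gives for $t>0$
\begin{equation}\label{e:RD}
\|xb\|_0\le C_t\min\big(\|x\|_t\|b\|_0,\ \|x\|_0\|b\|_t\big).
\end{equation}
Hence an element of $\ell^2_t$ acts boundedly, on either side, on $\ell^2_s$ for $|s|<t$, with absolutely convergent sums. In particular $\A=\bigcup_{t>0}\ell^2_t(\Gamma;\C)$ is a $*$-algebra. For $s>0$ we also use the Hilbert space $\B_s$ with norm $\|w\cdot x\|_0$, where
\[ w(g)=(1+|g|)^\kappa e^{s|g|}. \]
Convolution is continuous on $\B_s$, because $w(pq)\le C(w(p)e^{s|q|}+e^{s|p|}w(q))$.

If $x\in M_m(\A)$, then $\|\Lambda^sx\Lambda^{-s}-x\|=O(s)$ by \eqref{e:RD}. So if $x$ is invertible on $\ell^2$, it is invertible on $\ell^2_s$ for small $s$, and $x^{-1}\in M_m(\A)$. This is the argument of \cite{CT73}. It applies uniformly to $x-z$ for $z$ on a contour in the resolvent set, so the Riesz projections of $x$ also lie in $M_m(\A)$.

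We denote by $\mathcal P$ the set of projections $1_{(1/2,\infty)}(x)$, where $x$ is a self-adjoint matrix over $\mathbb Q(i)[\Gamma]$ whose spectrum does not contain $1/2$. It is a countable set of matrices over $\A$.

\subsection{Cut-off functions}
A function $f:\Gamma\to\R$ is \emph{Lipschitz} with constant $L$ if $|f|\le L$ and $|f(p)-f(q)|\le L\varrho(p,q)$ for all $p,q$.

\begin{defn}
A family $(f_y)_{y\in\Gamma}$ is \emph{admissible} if the $f_y$ are Lipschitz with a common constant, and if there is $\delta>0$ such that $f_y(p)=0$ whenever $\varrho(p,y)\le4\delta$.
\end{defn}

For such a family, $f_y$ is supported in $B''$ when $y$ belongs to a $\delta$-cone $B$. Moreover $f_y(gy)\ne0$ implies $|gy|=|g|-|y|+O(1)$. By \eqref{e:count} we get, for every $t\in\R$,
\begin{equation}\label{e:upper}
\sum_{y\in\Sigma_n}\|f_y\cdot b\delta_y\|_t^2\le C\sum_{|g|\ge n-c}e^{2t(|g|-n)}|b(g)|^2 .
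\end{equation}

\begin{lem}\label{l:partition}
There is an admissible family of nonnegative functions such that $\chi_n(g)=\sum_{y\in\Sigma_n}f_y(gy)$ takes values in $[0,1]$, vanishes for $|g|<n-c$ and equals $1$ for $|g|\ge n+1$. For this family,
\begin{equation}\label{e:lower}
\sum_{|g|\ge n+1}|b(g)|^2\le C\sum_{y\in\Sigma_n}\|f_y\cdot b\delta_y\|_0^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $\theta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ on $[e^{-a},1]$. The family $\tilde f_y=\theta(\varrho(\cdot,y))$ is admissible by \eqref{e:triangle}. For $y\in\Sigma_n$ put
\[ f_y(p)=\frac{\tilde f_y(p)}{\max\big(1,\sum_{y'\in\Sigma_n}\tilde f_{y'}(py^{-1}y')\big)}. \]
On the support of $\tilde f_y$, only the $y'$ with $|y^{-1}y'|\le C$ contribute to the sum. A right translation by $\gamma$ changes Gromov products by at most $|\gamma|$, so the $f_y$ are uniformly Lipschitz. The assertions on $\chi_n$ follow from \eqref{e:exist} and the support condition. The sum defining $\chi_n(g)$ has a bounded number of nonzero terms, which gives \eqref{e:lower}.
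\end{proof}

\subsection{Commutators}
Decay rates can always be decreased, and from now on all of them belong to $(0,a/4]$. For such a rate $t$,
\[ e^{t|p|}\varrho(p,q)^{1/2}\le e^{t|p|-2t(p|q)}=e^{t|pq^{-1}|}e^{-t|q|}, \]
so that \eqref{e:RD} gives
\begin{equation}\label{e:majorant}
\Big\|\,p\mapsto\sum_q|X(pq^{-1})|\,\varrho(p,q)^{1/2}\,|\xi(q)|\,\Big\|_t\le C\|X\|_t\|\xi\|_{-t/2}.
\end{equation}
In particular, if $f$ is Lipschitz with constant $L$, the commutator $[X,f]\xi=X(f\cdot\xi)-f\cdot X\xi$ satisfies
\begin{equation}\label{e:commutator}
\|[X,f]\xi\|_t\le CL\|X\|_t\|\xi\|_{-t/2}.
\end{equation}
The left side has the same decay as $X$, although $\xi$ is allowed to grow. This is the reason for using exponential weights.

To sum this inequality over translates of a function $b$, we set
\[ [b]_{n,t}^2=\sum_ge^{-\frac t2\left||g|-n\right|}|b(g)|^2 . \]

\begin{lem}\label{l:blocks}
Let $F,F'$ be separated sets and $(f_y)$ an admissible family. There is a constant $C$, independent of $n$, $b$ and $X$, such that
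\begin{gather}
\|\Lambda^{-t/2}\,b\,1_{\Sigma_n}\|\le C[b]_{n,t},\label{e:b1}\\
\|\Lambda^{-t/2}\,1_F\,b\,1_{F'\cap\Sigma_n}\|_{\HS}\le C[b]_{n,t},\label{e:b2}\\
\|\Lambda^{t}\,1_F\,X\,1_{F'}\,\Lambda^{t/2}\|_{\HS}\le C\|X\|_t,\label{e:b3}\\
\sum_{y\in\Sigma_n}\|[X,f_y]\,b\delta_y\|_t^2\le C\|X\|_t^2\,[b]_{n,t}^2.\label{e:b4}
\end{gather}
In the first three lines the products are compositions of operators, the indicator functions acting by multiplication.
\end{lem}

\begin{proof}
If $y\in\Sigma_n$ and $g=qy^{-1}$, then $|q|\ge\left||g|-n\right|-1$. The kernel in \eqref{e:b1} is therefore bounded by $Ce^{-t|q|/4}\tilde b(qy^{-1})$, where $\tilde b\ge0$ and $\|\tilde b\|_0=[b]_{n,t}$. We obtain \eqref{e:b1} by applying \eqref{e:RD} to the adjoint. The same bound on the kernel, with \eqref{e:count}, gives \eqref{e:b2}. On $F\times F'$ we have $e^{2t|p|+t|q|}\le Ce^{2t|pq^{-1}|}e^{-t|q|}$, and \eqref{e:b3} follows by using \eqref{e:count} for $q$ in each $\Sigma_j$.

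By \eqref{e:commutator}, each single term of \eqref{e:b4} is at most a constant times the right side. We can thus restrict the sum to a $\delta$-cone $B$. Split $b\delta_y$ into its parts supported in $\Gamma\setminus B'$ and in $B'$. The first is handled by \eqref{e:commutator} and \eqref{e:b2}. On the second, $[X,f_y]$ acts as $-f_y1_{B''}X1_{B'}$. Its contribution is at most a constant times the squared Hilbert-Schmidt norm of
\[ \big(\Lambda^t1_{B''}X1_{B'}\Lambda^{t/2}\big)\big(\Lambda^{-t/2}\,b\,1_{\Sigma_n}\big), \]
which is estimated by \eqref{e:b3} and \eqref{e:b1}.
\end{proof}

\subsection{Exponential decay}
We will need a version of the hole-filling argument of \cite{Wid71}. Write $w_n=(1+n)^{2\kappa}e^{2sn}$.

\begin{lem}\label{l:hole}
Given $C_0,\gamma>0$, there is $s_0>0$ with the following property. Let $a_j,r_n\ge0$ satisfy $\sum_ja_j<\infty$ and
\[ \sum_{j>n}a_j\le C_0\sum_{j\ge0}e^{-\gamma|j-n|}a_j+r_n\qquad(n\in\N). \]
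Then for $0<s\le s_0$ we have $\sum_jw_ja_j\le C\big(\sum_ja_j+\sum_nw_nr_n\big)$, with $C$ independent of the two sequences.
\end{lem}

\begin{proof}
Multiply by $w_n$ and sum over $n\le N$. Put $i=\min(j,N)$. If $s\le\gamma/4$, the coefficient of $a_j$ on the right is at most $C_1w_i$, where $C_1$ depends only on $C_0,\gamma,\kappa$. On the left it is at least $\sum_{n<i}w_n$. This exceeds $2C_1w_i$ for $i\ge j_0$, provided that $s$ is small and $j_0$ is large in terms of $C_1$ and $\kappa$. For $N\ge j_0$, the terms $j\ge j_0$ on the right can then be absorbed. We conclude by letting $N\to\infty$.
\end{proof}

\section{Stable subspaces}\label{s:stable}

\subsection{Definition and examples}
Let $J$ be a subspace of $\ell^2_t(\Gamma;\C^k)$. A \emph{row in $J$} is a sequence $X=(x_1,x_2,\ldots)$ of elements of $J$ with $\|X\|_t^2=\sum_i\|x_i\|_t^2<\infty$. It defines a bounded convolution operator $\xi\mapsto\sum_ix_i\xi_i$ from $\ell^2(\Gamma;\ell^2(\N))$ to $\ell^2(\Gamma;\C^k)$, and $\ker X$ denotes the kernel of this operator.

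\begin{defn}
The subspace $J$ is \emph{stable} if it is closed in $\ell^2_t$, and if $X(f\cdot\xi)\in J$ for every row $X$ in $J$, every $\xi\in\ker X$ and every Lipschitz function $f$.
\end{defn}

In this situation $X(f\cdot\xi)=[X,f]\xi$, so the whole space is stable by \eqref{e:commutator}. Intersections of stable subspaces are stable. The other examples we need are the following.

\begin{prop}\label{p:annihilator}
Let $(u_j)$ be a bounded sequence in $\ell^2(\Gamma;M_{l,k}(\C))$. Then $J=\{x\in\ell^2_t(\Gamma;\C^k):\|u_jx\|_0\to0\}$ is stable.
\end{prop}

\begin{proof}
We have $\|u_jx\|_0\le C\|x\|_t$, so $J$ is closed. Let $X,\xi,f$ be as in the definition and $h=[X,f]\xi$. By dominated convergence, $\|u_jX\|_0\to0$.

We may assume that $0\le f<1$. Fix an integer $N$. For $0\le i<N$, let $F_i=f^{-1}([\frac iN,\frac{i+1}N))$, let $f_i$ be the truncation of $f$ to the interval $[\frac{i-1}N,\frac{i+2}N]$, and let $f_i'=f-f_i$. Then $h=h_i+h_i'$, with $h_i=[X,f_i]\xi$ and $h_i'=[X,f_i']\xi$.

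We first show that $\|1_{F_i}\cdot u_jh_i'\|_0\to0$ as $j\to\infty$. For $0<\eps\le t/4$, put $\xi_\eps=\Lambda^{-\eps}\xi$ and $z_\eps=f_i'\cdot X\xi_\eps$, so that
\begin{equation}\label{e:regularize}
[X,f_i']\xi_\eps=X(f_i'\cdot\xi_\eps)-z_\eps .
\end{equation}
The left side tends to $h_i'$ in $\ell^2_t$ as $\eps\to0$, by \eqref{e:commutator}. For fixed $\eps$, we have $\|u_jX(f_i'\cdot\xi_\eps)\|_0\to0$ by \eqref{e:RD}. Since $X\xi=0$ and
\[ |e^{-\eps|q|}-e^{-\eps|p|}|\le\eps\,e^{-\eps|p|}\,|pq^{-1}|\,e^{\eps|pq^{-1}|}, \]
we also have $\|z_\eps\|_\eps\le C\eps$, and therefore $\sum_n\|1_{\Sigma_n}\cdot z_\eps\|_0\le C\sqrt\eps$. The values of $f$ on $F_i$ and on the support $F'$ of $f_i'$ differ by at least $1/N$, so these sets are separated. By \eqref{e:count}, the operators $1_{F_i}u_j1_{F'\cap\Sigma_n}$ have uniformly bounded Hilbert-Schmidt norms. Hence $\|1_{F_i}\cdot u_jz_\eps\|_0\le C_N\sqrt\eps$ for all $j$. The claim follows from \eqref{e:regularize} by letting $j\to\infty$ and then $\eps\to0$.

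The sets $F_i$ partition $\Gamma$, so $\limsup_j\|u_jh\|_0^2\le C\sum_i\|h_i\|_t^2$, with $C$ independent of $N$. Finally
\[ \sum_i|f_i(p)-f_i(q)|^2\le\frac9N|f(p)-f(q)|\le\frac CN\varrho(p,q). \]
Minkowski's inequality and \eqref{e:majorant} give $\sum_i\|h_i\|_t^2\le C/N$. As $N$ is arbitrary, $h\in J$.
\end{proof}

\subsection{Finite generation}

\begin{thm}\label{t:presentation}
Let $J\ne0$ be a stable subspace of $\ell^2_t(\Gamma;\C^k)$. There exist a $k\times m$ matrix $X$ with columns in $J$, an $m\times m$ projection $P\in\mathcal P$ and $s>0$ such that:
\begin{enumerate}
\item $X$ is injective on $P\ell^2$;
\item every $x\in J$ is equal to $Xb$ for some $b\in P\ell^2$;
\item the resulting linear map $D:x\mapsto b$ is bounded from $J$ to $\ell^2_s$.
\end{enumerate}
\end{thm}

\begin{rem}
The use of commutators with cut-offs to study kernels of convolution operators goes back to the work of Linnell on free groups \cite{Lin93}. The recent preprint \cite{SAC26} on the Atiyah conjecture also works with rapid decay, exponential weights and a visual metric. Theorem \ref{t:presentation} implies that conjecture for torsion-free hyperbolic groups, and we claim no novelty for this consequence.
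\end{rem}

\begin{proof}
We start from an infinite row, chosen by maximizing a determinant as in Lewis's theorem on subspaces of $L^p$ \cite{Lew78}.

\begin{lem}\label{l:lewis}
There is a row $Y$ in $J$ such that every $x\in J$ can be written $x=Y\beta$ with $\|\beta\|_0\le\sqrt k\,\|x\|_t$.
\end{lem}

\begin{proof}
Let $\mathcal D$ be the set of operators $YY^*$, where $Y$ is a row in $J$ with $\|Y\|_t\le1$. It is the image of the set of positive operators on $J$ with trace at most $1$, under the linear map that sends $x\otimes\bar x$ to $xx^*$. By \eqref{e:RD}, this map factors through the trace class of $\ell^2_{t/2}$, and the inclusion $J\subset\ell^2_{t/2}$ is compact. So $\mathcal D$ is convex and compact in operator norm.

For $\eps>0$, let $M_\eps$ maximize $\tau(\log(M+\eps))$ over $M\in\mathcal D$. Let $x\in J$ with $\|x\|_t=1$. Differentiating along the segment from $M_\eps$ to $xx^*$ gives
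\[ \langle(M_\eps+\eps)^{-1}x,x\rangle=\tau\big((M_\eps+\eps)^{-1}xx^*\big)\le\tau\big((M_\eps+\eps)^{-1}M_\eps\big)\le k . \]
Let $M=YY^*$ be a limit point of $M_\eps$ as $\eps\to0$. By monotonicity of the resolvent, $\langle(M+\eps)^{-1}x,x\rangle\le k$ for every $\eps>0$. The vectors $\beta_\eps=Y^*(M+\eps)^{-1}x$ then satisfy $\|\beta_\eps\|_0^2\le k$ and $\|Y\beta_\eps-x\|_0^2\le k\eps$. We take for $\beta$ a weak limit point.
\end{proof}

Let $Q$ be the orthogonal projection onto $\ker Y$, and $R=1-Q$. Then $R$ is a convolution operator with $\|R\|_0^2=\tau(R)\le k$. By the lemma,
\begin{equation}\label{e:lewis}
\|R\beta\|_0\le\sqrt k\,\|Y\beta\|_t\qquad\text{whenever }\beta\in\ell^2\text{ and }Y\beta\in J.
\end{equation}

Let us show that $\vartheta(N)=\sum_{|g|\ge N}|R(g)|^2$ decays faster than every power of $N$. Since $J$ is stable, \eqref{e:lewis} gives
\begin{equation}\label{e:cut}
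\|RfQ\xi\|_0\le\sqrt k\,\|[Y,f]Q\xi\|_t
\end{equation}
for all $\xi\in\ell^2$ and all Lipschitz $f$.

Partition the complement of a finite set into $\delta$-cones, with $\delta=e^{-a}/10$. Let $B_1,B_2$ be two of these cones, such that $(p|y)\le1$ for some $(p,y)\in B_1\times B_2$. Then $\varrho\ge8\delta$ on $B_1\times B_2$. Taking a function of $\varrho(\cdot,y_0)$ with $y_0\in B_2$, we find a Lipschitz function $f$ that vanishes at all points within $\varrho$-distance $\delta$ of $B_2$, and equals $1$ at all points within $\varrho$-distance $\delta$ of $B_1$. The family equal to $f$ for $y\in B_2$ and to $0$ for other $y$ is admissible.

We apply \eqref{e:cut} to an orthonormal basis of the functions supported in $B_2\cap\Sigma_n$. We have
\[ [Y,f]\,Q\,1_{B_2\cap\Sigma_n}=-f\,Y\,1_{B_2\cap\Sigma_n}-[Y,f]\,R\,1_{B_2\cap\Sigma_n}, \]
so \eqref{e:upper} and \eqref{e:b4} give
\[ \|RfQ\,1_{B_2\cap\Sigma_n}\|_{\HS}^2\le Ce^{-2tn}+C[R]_{n,t}^2 . \]
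The same bound holds with $B_1$ in place of $B_2$, because $RfQ=-R(1-f)Q$. On $B_1\times B_2$, the kernel of $R$ coincides with that of $fR-Rf=(RfQ)^*-RfQ$. Summing over $n\ge N$ and over the pairs of cones, we obtain for large $N$
\[ \sum_{|p|,|y|\ge N,\ (p|y)\le1}|R(py^{-1})|^2\le C\vartheta(N/2)+Ce^{-tN/4}. \]
By \eqref{e:exist}, used for $N\le n<2N$, each $g$ with $|g|\ge3N$ occurs at least $N$ times as $py^{-1}$ on the left. Hence
\[ N\vartheta(3N)\le C\vartheta(N/2)+Ce^{-tN/4}, \]
and by induction $\vartheta(N)=O(N^{-j})$ for all $j$.

By the rapid decay property, $R$ is a norm limit of finite self-adjoint matrices over $\mathbb Q(i)[\Gamma]$. So there is $P\in\mathcal P$, acting on the first $m$ coordinates, with $\|R-P\|<1/2$. Let $X$ consist of the first $m$ columns of $Y$. The operator $R$ maps the range of $P$ bijectively onto that of $R$, which proves (1) and (2). Moreover $\|P\beta\|_0\le\|R\beta\|_0+\frac12\|\beta\|_0$, so that \eqref{e:lewis} gives
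\begin{equation}\label{e:apriori}
\|\beta\|_0\le2\sqrt k\,\|X\beta\|_t+2\|(1-P)\beta\|_0
\end{equation}
for all $\beta\in\ell^2(\Gamma;\C^m)$ with $X\beta\in J$.

It remains to prove (3). Let $x\in J$ and $b=Dx$. By \eqref{e:apriori}, $\|b\|_0\le C\|x\|_t$. Take the family of lemma \ref{l:partition}, and $y\in\Sigma_n$ with $n$ so large that $f_y(y)=0$. The vector $(b\delta_y,-\delta_y)$ is in the kernel of the row $(X,x)$. By stability, $\beta_y=f_y\cdot b\delta_y$ satisfies $X\beta_y\in J$. We have
\[ X\beta_y=[X,f_y]b\delta_y+f_y\cdot x\delta_y,\qquad(1-P)\beta_y=-[P,f_y]b\delta_y . \]
Choose $t_1\le t$ with $P\in\ell^2_{t_1}$. Combining \eqref{e:lower}, \eqref{e:apriori}, \eqref{e:b4} and \eqref{e:upper}, we get
\[ \sum_{|g|\ge n+1}|b(g)|^2\le C[b]_{n,t_1}^2+Ce^{-2tn}\|x\|_t^2 . \]
After increasing $C$, this holds for small $n$ too. Lemma \ref{l:hole}, with $a_j=\|1_{\Sigma_j}\cdot b\|_0^2$ and $s<t$ small, gives $\|b\|_s\le C\|x\|_t$.
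\end{proof}

\section{Division and weighted estimates}\label{s:division}
In this section $S\in M_{k,l}(\ell^2_{t_0})$ is a matrix which is injective on $\ell^2(\Gamma;\C^l)$. It need not be bounded below on this space.

\begin{prop}\label{p:division}
For every $0<t\le t_0$ there exist $s>0$ and $K_t$ such that $\|b\|_s\le K_t\|Sb\|_t$ for all $b\in\A^l$ with $Sb\in\ell^2_t$.
\end{prop}

\begin{proof}
Let $J$ be the smallest stable subspace containing $S\A^l\cap\ell^2_t$, and let $X,P,D$ be given by theorem \ref{t:presentation}. We apply $D$ to matrices column by column. Put $U=D(S)$, so that $S=XU$ and $U=PU$.

We claim that $U^*$ is bounded below on $P\ell^2$. Otherwise there are row vectors $u_j=u_jP$ with $\|u_j\|_0=1$ and $\|u_jU\|_0\to0$. Consider the closed subspace
\[ J'=\{x\in J:\|u_jD(x)\|_0\to0\}. \]
It contains $S\A^l\cap\ell^2_t$, since $D(Sb)=Ub$. It is also stable. Indeed, let $Y$ be a row in $J'$ and $\xi\in\ker Y$. Then $Z=D(Y)$ is a row in some $\ell^2_s$, and $Y=XZ$. As $X$ is injective on $P\ell^2$, we have $Z\xi=0$ and $D(Y(f\cdot\xi))=Z(f\cdot\xi)$. Proposition \ref{p:annihilator} shows that $Y(f\cdot\xi)\in J'$.

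By minimality $J'=J$, so $\|u_jD(X)\|_0\to0$. But $D(X)P=P$, because both sides take values in $P\ell^2$ and have the same image under $X$. Hence $u_j=u_jD(X)P\to0$, a contradiction which proves the claim.

The matrix $V=U^*(UU^*+1-P)^{-1}$ therefore has entries in $\A$, and $UV=P$. If $x=Sb$ is as in the statement, then $x=XD(x)=SVD(x)$. So $b=VD(x)$, which gives the estimate.
\end{proof}

This inequality loses some decay. With a small weight the loss can be removed.

\begin{thm}\label{t:weighted}
For every sufficiently small $s>0$, there is $C$ such that $\|b\|_{\B_s}\le C\|Sb\|_{\B_s}$ for all $b\in\B_s^l$.
\end{thm}

\begin{proof}
Write $t=t_0$, and let $0<t'<t$. We first show that there is $K'$ such that
\begin{equation}\label{e:mixed}
\|b\|_0\le2K_t\|h\|_t+K'\|x\|_{t'}\qquad\text{whenever }b\in\A^l\text{ and }Sb=h+x .
\end{equation}
If not, we have sequences with $Sb_j=h_j+x_j$, $\|b_j\|_0=1$, $\|h_j\|_t\le1/(2K_t)$ and $\|x_j\|_{t'}\to0$. Along a subsequence, $h_j$ converges in $\ell^2_{t'}$ to some $h$ with $\|h\|_t\le1/(2K_t)$. By proposition \ref{p:division} at the rate $t'$, the $b_j$ converge in some $\ell^2_{s'}$ with $s'>0$. The limit $b\in\A^l$ satisfies $Sb=h$ and $\|b\|_0=1$. This contradicts the same proposition at the rate $t$.

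Now let $b$ be finitely supported and $x=Sb$. With the family of lemma \ref{l:partition}, apply \eqref{e:mixed} to
\[ S(f_y\cdot b\delta_y)=[S,f_y]b\delta_y+f_y\cdot x\delta_y . \]
By \eqref{e:lower}, \eqref{e:b4} and \eqref{e:upper},
\[ \sum_{|g|\ge n+1}|b(g)|^2\le C_0[b]_{n,t}^2+r_n,\qquad r_n=C'\sum_{|g|\ge n-c}e^{2t'(|g|-n)}|x(g)|^2 . \]
The constant $C_0$ does not depend on $t'$, so neither does the number $s_0$ of lemma \ref{l:hole}. Given $s<\min(s_0,t)$, take $t'=s/2$. Then $\sum_nw_nr_n\le C\|x\|_{\B_s}^2$, and $\|b\|_0\le C\|x\|_{\B_s}$ by proposition \ref{p:division}. Lemma \ref{l:hole} gives the estimate, which extends to $\B_s^l$ by density.
\end{proof}

\begin{rem}\label{r:projective}
Suppose that $S$ is only injective on $P\ell^2$, for some $P\in\mathcal P$. The matrix $\binom{S}{1-P}$ is then injective on $\ell^2$. So for small rates, both results of this section hold for the vectors $b$ with $b=Pb$.
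\end{rem}

\section{Factorization of degenerate operators}\label{s:factorization}

\begin{defn}
A self-adjoint matrix $T\in M_k(\A)$ is \emph{degenerate} if there are bounded positive convolution operators $\phi_j$ on $\ell^2(\Gamma;\C^k)$ such that $\tau(\phi_j)=1$ and $\|\phi_j\|_0\,\|T\phi_j\|_0\to0$.
\end{defn}

In the application, the $\phi_j$ will come from spectral projections on small intervals around a point of infinite density.

\begin{thm}\label{t:factorization}
Let $T$ be degenerate and injective on $\ell^2$. There exist an $m\times m$ projection $P\in\mathcal P$, matrices $S=SP\in M_{k,m}(\A)$ and $U=PU\in M_{m,k}(\A)$, and a function $\phi\in\bigcap_{\eps>0}\ell^2_{-\eps}(\Gamma;M_k(\C))$ such that:
\begin{enumerate}
\item $T=SU$, and both $S$ and $U^*$ are injective on $P\ell^2$;
\item $\tau(\phi)=1$, and $\tau(\phi x)\ge0$ for every positive operator $x\in M_k(\A)$;
\item $\phi S=0$ and $U\phi=0$.
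\end{enumerate}
\end{thm}

\begin{rem}
The proof rests on identity \eqref{e:isotropy} below. When $\phi$ is the projection onto a kernel, identities of this type are used in \cite{MSW17} to exclude atoms by lowering the degree of a noncommutative polynomial.
\end{rem}

\begin{proof}
Let $T\in\ell^2_t$. We have $|\tau(\phi_jx)|\le\|x\|\le C_\eps\|x\|_\eps$, so the $\phi_j$ are bounded in $\ell^2_{-\eps}$ for every $\eps>0$. After passing to a subsequence, they converge in all these spaces to a function $\phi=\phi^*$, which satisfies (2). Since $\|\phi_j\|_0\ge k^{-1/2}$, we have $\|T\phi_j\|_0\to0$. Hence $T\phi=0$ and $\phi T=0$.

Put $J=\{x\in\ell^2_t(\Gamma;\C^k):\phi x=0\}$. The form $\langle\phi x,x\rangle=\lim_j\|\phi_j^{1/2}x\|_0^2$ is nonnegative, so it vanishes exactly on $J$. As $\|\phi_j^{1/2}\|_0=1$, proposition \ref{p:annihilator} shows that $J$ is stable. It contains the columns of $T$. Let $X,P,s,D$ be given by theorem \ref{t:presentation}, and set $S=XP$ and $U=D(T)$. Then $T=SU$ and $\phi S=0$.

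Since $S$ is injective on $P\ell^2$, we have $\tau(P)\le k$. Since $U$ is injective, the projection onto the closure of its range has trace $k$, and so it equals $P$. This proves (1).

It remains to show that $U\phi=0$. If $f$ is Lipschitz, the entries of the kernel of $\phi_j[T,f]\phi_j$ are bounded by $C\|\phi_j\|_0\|T\phi_j\|_0$. By \eqref{e:commutator} we can pass to the limit, and obtain
\begin{equation}\label{e:isotropy}
\phi\,[T,f]\,\phi=0 .
\end{equation}
Let $v$ be a right translate of a column of $\phi$. It is enough to prove that $(Uv)(e)=0$.

With the family of lemma \ref{l:partition}, put
\[ h_y=T(f_y\cdot v\delta_y)=[T,f_y]v\delta_y . \]
By \eqref{e:isotropy}, $h_y\in J$. The function $v_n=(1-\chi_n)\cdot v$ has finite support, and
\[ \sum_{y\in\Sigma_n}h_y\delta_{y^{-1}}=T(\chi_n\cdot v)=-SUv_n . \]
By injectivity of $S$ on $P\ell^2$, we get $\sum_yD(h_y)\delta_{y^{-1}}=-Uv_n$. Evaluating at $e$ gives
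\begin{equation}\label{e:trace}
(Uv)(e)=-\lim_{n\to\infty}\sum_{y\in\Sigma_n}D(h_y)(y).
\end{equation}
We will write this sum as a trace, and split it into a part of small rank and a part of small norm.

Fix one of the $m$ coordinates, and denote again by $D$ the corresponding scalar valued map. Let $\eps>0$ be small. By proposition \ref{p:division} and remark \ref{r:projective}, $|b(e)|\le C_\eps\|Sb\|_\eps$ for all $b\in P\A^m$ with $Sb\in\ell^2_\eps$. By the Hahn-Banach theorem and invariance under right translations, there is a row vector $\psi\in\ell^2_{-\eps}$ such that
\[ D(h)=\psi h\qquad(h\in J). \]
For $\eps\le t/4$ we have $[\psi]_{n,t}+[v]_{n,t}\le C_\eps e^{\eps n}$.

We may restrict the sum \eqref{e:trace} to $B_n=B\cap\Sigma_n$, where $B$ is a $\delta$-cone and $\delta$ is the constant of the admissible family. Define linear maps on $\ell^2(B_n)$ by
\[ Y:\delta_y\mapsto f_y\cdot v\delta_y,\qquad Z=TY:\delta_y\mapsto h_y . \]
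The sum over $B_n$ is $\Tr(1_{B_n}DZ)$. The map $Z$ takes values in $J$, and $Y=1_{B''}Y$. By \eqref{e:b4} and \eqref{e:upper},
\[ \|\Lambda^tZ\|_{\HS}+\|\Lambda^{-t/4}Y\|_{\HS}\le C_\eps e^{\eps n}. \]
Choose $\omega>0$ such that the balls of radius $r$ have at most $Ce^{\omega r}$ elements. There is an orthogonal projection $\pi$ on $\ell^2(B_n)$, of rank at most $Ce^{\omega r}$, such that all functions in the ranges of $Y(1-\pi)$ and $Z(1-\pi)$ vanish on $\{|g|\le r\}$. Thus
\begin{equation}\label{e:small}
\|\Lambda^{t/2}Z(1-\pi)\|_{\HS}+\|\Lambda^{-t/2}Y(1-\pi)\|_{\HS}\le C_\eps e^{\eps n-tr/4}.
\end{equation}
Since $D$ is bounded from $J$ to $\ell^2_s$, the part of small rank satisfies
\[ |\Tr(1_{B_n}DZ\pi)|\le C_\eps e^{\omega r-sn+\eps n}. \]
In the other part we replace $D$ by $\psi$, and write
\begin{align*}
1_{B_n}\psi Z(1-\pi)&=\big(1_{B_n}\psi1_{\Gamma\setminus B'}\Lambda^{-t/2}\big)\big(\Lambda^{t/2}Z(1-\pi)\big)\\
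&\quad+\big(1_{B_n}\psi\Lambda^{-t}\big)\big(\Lambda^t1_{B'}T1_{B''}\Lambda^{t/2}\big)\big(\Lambda^{-t/2}Y(1-\pi)\big).
\end{align*}
Each product contains two Hilbert-Schmidt factors. By \eqref{e:b1} and \eqref{e:b2} applied to $\psi^*$, and by \eqref{e:b3} and \eqref{e:small},
\[ |\Tr(1_{B_n}DZ(1-\pi))|\le C_\eps e^{2\eps n-tr/4}. \]
Take $r=sn/(2\omega)$. As $s$ does not depend on $\eps$, we can choose $\eps<\min(s/2,\,st/(16\omega))$. Both traces then tend to $0$, and \eqref{e:trace} gives $(Uv)(e)=0$.
\end{proof}

\section{Degenerate energies as critical values}\label{s:critical}

\begin{thm}\label{t:countable}
Let $I\subset\R$ be open, and let $T:I\to M_k(\ell^2_t)$ be a real analytic family of self-adjoint operators with $T'(E)\le-1$. The set of $E\in I$ such that $T(E)$ is degenerate and injective on $\ell^2$ is countable.
\end{thm}

\begin{rem}
For a noncommutative polynomial $T$, the values of $E$ for which $T-E$ factorizes are the subject of the free Bertini theorem \cite{Vol20}. We do not use that result.
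\end{rem}

\begin{proof}
Suppose that the set is uncountable. For each of its elements $E$, choose $P,S,U,\phi$ as in theorem \ref{t:factorization}. Choose also a rational number $s\in(0,t)$ such that $P,S,U$ have entries in $\B_s$, and such that $\binom S{1-P}$ and $\binom{U^*}{1-P}$ are bounded below on $\B_s^m$. This is possible by theorem \ref{t:weighted}. Uncountably many $E$ have the same $P$ and the same $s$, which we now fix. We write $\B=\B_s$.

Consider the real analytic map
\[ \Phi:I\times M_{k,m}(\B)P\times PM_{m,k}(\B)\to M_k(\B),\qquad\Phi(E,S,U)=SU-T(E). \]
Call a zero of $\Phi$ \emph{marked} if there is a function $\phi$ with the properties (2) and (3) of theorem \ref{t:factorization}. At a marked zero, a vector $(\dot E,\dot S,\dot U)$ in the kernel of $d\Phi$ satisfies
\[ \dot E\,\tau(\phi T'(E))=\tau(\phi\dot SU)+\tau(\phi S\dot U)=\tau(U\phi\dot S)=0 . \]
Since $\tau(\phi T'(E))\le-1$, we conclude that
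\begin{equation}\label{e:critical}
dE\text{ vanishes on }\ker d\Phi\text{ at every marked zero.}
\end{equation}

The domain of $\Phi$ is separable. So one of the chosen triples, say $(E_0,S_0,U_0)$, has uncountably many of the others in each of its neighbourhoods. To describe the zeros of $\Phi$ near this point we need a suitable left inverse of $S_0$.

\begin{lem}\label{l:inverse}
There is a bounded operator $L:\B^k\to P\B^m$ such that $L(S_0b)=b$ for $b\in P\B^m$, and such that the commutator of $L$ with right convolution by any element of $\B$ is compact.
\end{lem}

\begin{proof}
Consider the bounded operators between powers of $\B$ that commute with all right translations modulo compact operators. This class is closed under sums, products, inverses and norm limits. As $\C[\Gamma]$ is dense in $\B$, its members commute with all right convolutions modulo compact operators. It contains the left convolutions.

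Let us check that it contains their adjoints for the scalar product of $\B$. By density it is enough to treat a left translation by $\gamma$. Its adjoint is $b\mapsto\sigma\cdot(\delta_{\gamma^{-1}}b)$, where $\sigma(g)=w(\gamma g)^2/w(g)^2$ is bounded. For fixed $y$, as $g\to\infty$,
\[ \log\sigma(gy^{-1})-\log\sigma(g)=4s\big((g|y)-(\gamma g|y)\big)+o(1). \]
This tends to $0$, because $|\varrho(g,y)-\varrho(\gamma g,y)|\le\varrho(g,\gamma g)\to0$ and $\varrho(\cdot,y)\ge e^{-a|y|}$. So multiplication by $\sigma$ belongs to the class, as required.

Now let $A$ be the left convolution by $\binom{S_0}{1-P}$ on $\B^m$, and $A^\dagger$ its adjoint. As $A$ is bounded below, we can take $L(x)=P(A^\dagger A)^{-1}A^\dagger\binom x0$.
\end{proof}

We apply $L$ to matrices column by column, and restrict $\Phi$ to the affine slice
\[ \mathcal S=\{(E,S,U):L(S)P=P\}, \]
which contains $(E_0,S_0,U_0)$. If $S$ is close to $S_0$, the linear map $\alpha\mapsto L(S\alpha)P$ on $PM_m(\B)P$ is close to the identity. So there is $\alpha$ close to $P$, and thus invertible in this algebra, such that $(E,S\alpha,\alpha^{-1}U)\in\mathcal S$. This change preserves marked zeros and the value of $E$. Every neighbourhood of $(E_0,S_0,U_0)$ in $\mathcal S$ therefore contains marked zeros with uncountably many values of $E$.

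Let $(\dot E,\dot S,\dot U)$ be tangent to $\mathcal S$, and put $z=\dot SU_0+S_0\dot U$. We have $L(\dot S)U_0=L(\dot S)PU_0=0$. Hence $L(z)=K(\dot S)+\dot U$, where
\[ K(\dot S)=L(\dot SU_0)-L(\dot S)U_0 \]
defines a compact operator by lemma \ref{l:inverse}. The lower bound for $U_0^*$ gives $\|\dot S\|_\B\le C\|\dot SU_0\|_\B=C\|z-S_0\dot U\|_\B$. It follows that, at $(E_0,S_0,U_0)$,
\[ \|\dot S\|_\B+\|\dot U\|_\B\le C\big(\|d\Phi(\dot E,\dot S,\dot U)\|_\B+|\dot E|+\|K(\dot S)\|_\B\big). \]
So the differential of $\Phi|_{\mathcal S}$ at this point has finite dimensional kernel and closed range.

Compose $\Phi|_{\mathcal S}$ with the orthogonal projection onto that range, the spaces being regarded as real Hilbert spaces. By the analytic implicit function theorem, the zeros of the composition near $(E_0,S_0,U_0)$ form a finite dimensional real analytic manifold. In this manifold, the zeros of $\Phi$ form a real analytic set, with equation $\|\Phi\|_\B^2=0$.

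A real analytic set is a countable union of connected analytic submanifolds (see \cite{BM88}). On each of them, the marked zeros are critical points of the function $E$, by \eqref{e:critical}. The critical set is again a countable union of connected analytic submanifolds, and $E$ is constant on each of these. So $E$ takes only countably many values on the marked zeros in $\mathcal S$ near $(E_0,S_0,U_0)$, which is a contradiction.
\end{proof}

\section{Spectral consequences}\label{s:spectrum}

\begin{proof}[Proof of theorem \ref{t:main}]
After decreasing $t$, the kernel $H$ belongs to the version of $\B_t$ in which the values are bounded operators on $\K$, with the operator norm. Convolution is continuous on this Banach space, and the operator $H$ is bounded.

Fix $\eps>0$. Given an orthogonal projection $\Pi$ of finite rank $k$ on $\K$, write $H$ in blocks $H_{ij}$ along $\Pi\K\oplus(1-\Pi)\K$. As each $H(g)$ is compact, dominated convergence allows us to make the norm of $H_{22}$ in $\B_t$ arbitrarily small. We choose $\Pi$ such that $\|H_{22}\|<\eps$, and such that the Neumann series of $(H_{22}-E)^{-1}$ converges in $\B_t$ for $|E|>\eps$. If $\K$ is finite dimensional, we take $\Pi=1$.

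On $I=\{E\in\R:|E|>\eps\}$, the Schur complement
\[ T(E)=H_{11}-E-H_{12}(H_{22}-E)^{-1}H_{21} \]
is an analytic self-adjoint family in $M_k(\ell^2_t)$ with $T'(E)\le-1$. It is injective on $\ell^2$ unless $E$ is an eigenvalue of $H$. It also satisfies
\begin{equation}\label{e:schur}
T(E)\Pi=W(E)(H-E),\qquad W(E)=\big(1,\ -H_{12}(H_{22}-E)^{-1}\big).
\end{equation}

Define a measure by $\mu(F)=\tau(\Pi1_F(H)\Pi)$. When $\Pi=1$, it is the density of states. Suppose that $F\subset I$ and $\mu(F)=0$. Then $\Pi1_F(H)=0$, so every $u$ in the range of $1_F(H)$ satisfies $Hu=H_{22}u$. As $\|Hu\|_0\ge\eps\|u\|_0$, we get $1_F(H)=0$. On $I$, all the spectral measures of $H$ are thus absolutely continuous with respect to $\mu$.

Let $E\in I$, and suppose that $\mu(F_j)/\eta_j\to\infty$ for some intervals $F_j=[E-\eta_j,E+\eta_j]$ with $\eta_j\to0$. The operators $\phi_j=\mu(F_j)^{-1}\Pi1_{F_j}(H)\Pi$ are positive and have trace $1$. Since $\|1_{F_j}(H)\Pi\|_0^2=\mu(F_j)$, identity \eqref{e:schur} gives
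\[ \|\phi_j\|_0\,\|T(E)\phi_j\|_0\le\|W(E)\|\,\frac{\eta_j}{\mu(F_j)}\to0 . \]
So $T(E)$ is degenerate. By theorem \ref{t:countable}, and because $H$ has countably many eigenvalues, there are only countably many such $E$.

By the theorem of de la Vall\'ee Poussin, the singular part of $\mu$ is carried by the points where its density is infinite. On $I$, it is therefore purely atomic. Letting $\eps\to0$ along a sequence proves both assertions.
\end{proof}

\begin{proof}[Proof of theorem \ref{t:cayley}]
By theorem \ref{t:main}, we only have to exclude eigenvalues. This is a case of the Atiyah conjecture (see \cite{SAC26}), and we include the deduction from theorem \ref{t:presentation}.

Let $H\in\C[\Gamma]$ be self-adjoint and not a scalar, and let $Q$ be the projection onto $\ker(H-E)$ for some $E\in\R$. The space $J=\{x\in\ell^2_t:Qx=0\}$ is stable by proposition \ref{p:annihilator}, and contains $H-E\ne0$. Theorem \ref{t:presentation} provides a nonzero projection $P\in\mathcal P$, and a convolution operator that maps $P\ell^2$ injectively into $(1-Q)\ell^2$. So $0<\tau(P)\le1-\tau(Q)$.

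For a torsion-free hyperbolic group, every projection in a matrix algebra over the reduced $C^*$-algebra has integer trace (\cite{Pus02,MY02}). Hence $\tau(P)=1$ and $Q=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{t:manifold}]
Let $\mathcal L$ be the lifted operator, which is essentially self-adjoint and bounded below. Let $\mathcal F$ be a relatively compact measurable fundamental domain for the deck group $\Gamma$, and let $\K$ be the space of $L^2$ sections over $\mathcal F$. Restriction to the sets $g^{-1}\mathcal F$ identifies the $L^2$ sections over $\widetilde M$ with $\ell^2(\Gamma;\K)$. The deck group acts by right translations, so $H=e^{-\mathcal L}$ is a convolution operator.

The integral kernel of $e^{-\mathcal L}$ is bounded by $Ce^{-c\,d(x,y)^2}$, where $d$ is the Riemannian distance. This follows from the Gaussian bound for the scalar heat kernel \cite{CLY81} and from semigroup domination \cite{HSU80}. As $\Gamma$ is quasi-isometric to $\widetilde M$, the operators $H(g)$ are Hilbert-Schmidt and $\|H(g)\|\le Ce^{-c'|g|^2}$. Theorem \ref{t:main} applies to $H$, and the change of variable $\lambda\mapsto e^{-\lambda}$ preserves spectral types.
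\end{proof}

\end{document}
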